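\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{coro}{Corollary}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb O}
\newcommand{\F}{\mathbb F}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\bS}{\mathbf S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bd}{\mathbf d}
\newcommand{\rc}{\mathrm c}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}

\begin{document}
\title[Integral and modular Springer correspondence]{The Springer correspondence with integral and modular coefficients for classical groups, Lie algebras and their duals}
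\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the category of equivariant perverse sheaves, with $\ell$-adic integral or mod $\ell$ coefficients, on the nilpotent variety of a Lie algebra of type $B$, $C$ or $D$ in characteristic 2, on that of its dual, and on the unipotent variety of a group of type $B$, $C$ or $D$ in any characteristic. For every odd prime $\ell$ invertible in the base field, it is a sum of module categories of Schur algebras. The symbols of the ordinary Springer correspondence label its simple and standard objects. We obtain all decomposition numbers in terms of those of general linear groups, and we prove Mautner's cleanness conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group of type $B$, $C$ or $D$ over an algebraically closed field of characteristic $p$, with Lie algebra $\Lg$. The generalized Springer correspondence lists the simple equivariant perverse $\bar{\mathbb Q}_\ell$-sheaves on the unipotent variety of $G$. It was described by symbols by Lusztig \cite{Lu} and by Lusztig and Spaltenstein \cite{LS}. For $p=2$, Xue \cite{X1,X2} constructed the correspondence for $\Lg$ and $\Lg^*$. In \cite{X3}, extending work of Spaltenstein \cite{Spa}, she described it by symbols of the same kind.

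With coefficients of characteristic $\ell$ the category of perverse sheaves is in general not semisimple, and less is known. For $GL_n$, Mautner \cite{Ma} identified it with the category of modules over a Schur algebra. For complex classical groups and odd $\ell$, Juteau, Lecouvey and Sorlin \cite{JLS} computed the modular Springer correspondence of Juteau \cite{J2}, which concerns the simple quotients of the Springer sheaf. Achar, Henderson, Juteau and Riche \cite{AHJR2} constructed a modular generalized correspondence and classified the cuspidal pairs. In types $B,C,D$ they made the correspondence explicit for $\ell=2$. In \cite{AHJR4} they derived a block decomposition from Mautner's cleanness conjecture. They proved that conjecture when $\ell$ does not divide the order of the Weyl group, and in type $A$, the exceptional types, $B_4$, $C_3$ and $D_5$. The remaining classical cases are recorded as open in \cite{AC}. We know of no modular results for $\Lg$ or $\Lg^*$ of type $B,C,D$ when $p=2$.

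We show that the correspondences of \cite{Lu,LS,X3} come from an equivalence of abelian categories over a ring of $\ell$-adic integers (Theorem \ref{main}). This holds for $G$, $\Lg$ and $\Lg^*$, for all $p$, and for all odd $\ell\neq p$; so for $p=2$ there is no restriction on $\ell$. The ordinary correspondence is an input to the proof. The theorem gives the decomposition numbers and the modular induction series, and it completes the proof of the cleanness conjecture. The answer resembles the theorem of Gruber and Hiss \cite{GH} on finite classical groups at linear primes, which suggested its form. In the last section we extend the theorem to the other types in good characteristic.

\section{Recollections and outline}

\subsection{}\label{cases}
Let $\mathbf k$ be an algebraically closed field of characteristic $p\geq0$. Let $G$ be a semisimple group over $\mathbf k$ of type $B_n$, $C_n$ ($n\geq1$) or $D_n$ ($n\geq2$). We consider three $G$-varieties $\fX$:
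\begin{enumerate}
\item[(a)] $G$ is simply connected and $\fX=G$;
\item[(b)] $p=2$, $G$ is adjoint and $\fX=\Lg$;
\item[(c)] $p=2$, $G$ is simply connected and $\fX=\Lg^*$.
\end{enumerate}
Let $\cN\subset\fX$ be the unipotent or nilpotent variety. If $p\neq2$, the Cayley transform identifies $\cN$ with the nilpotent variety of $\Lg\cong\Lg^*$, compatibly with parabolic subgroups. So (a) covers these varieties too. If $p=2$ the choice of $G$ in its isogeny class is immaterial (see \cite[2.3]{X3}). If $p\ne2$ one passes to a central quotient by keeping the sheaves on which the kernel acts trivially.

We fix a maximal torus $T$ and a Borel subgroup containing it. For a parabolic subgroup $P=MU$, let $\fX_M$ be $M$, $\mathfrak m$ or $\mathfrak m^*$, and let $\fX_P$ be $P$, $\mathfrak p$ or the annihilator of $\mathrm{Lie}\,U$. These are the fixed locus and the attracting locus of a cocharacter of $G$. Let $i:\fX_P\to\fX$ and $q:\fX_P\to\fX_M$ be the natural maps, and let $\cN_M=\cN\cap\fX_M$. On equivariant derived categories we have the functors
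\[\Res_P=q_!i^*,\qquad \Res'_P=q_*i^!.\]
Let $\Ind_PB$ be the direct image, under the proper map $G\times^P\fX_P\to\fX$, of the complex defined by $q^*B[2\dim U]$. Then $\Ind_P$ is right adjoint to $\Res_P$ and left adjoint to $\Res'_P$. For standard $P$ we also write $\Ind_M$ and $\Res_M$. Tate twists are ignored. For $\mathbf k=\mathbb C$ one may use the complex topology throughout.

\subsection{}\label{coef}
Let $\ell\neq p$ be an odd prime and $\K$ a large finite extension of $\mathbb Q_\ell$. Let $\Z$ be its ring of integers, $\varpi$ a uniformizer and $\F=\Z/\varpi$. For $R=\K,\Z,\F$ let $\cM_R=\cM_R(G)$ be the category of $G$-equivariant perverse $R$-sheaves on $\cN$. We use the following standard facts (see \cite{J1}). The category $\cM_\Z$ is noetherian, with finitely generated $\Hom$ groups. Its objects killed by $\varpi$ form $\cM_\F$. We write $\bar B=B/\varpi B$; if $\bar B=0$ then $B=0$. A complex $B$ is perverse and torsion-free if and only if $\F\otimes^LB$ is perverse. A subobject is \emph{saturated} if the quotient by it is torsion-free.

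If $B$ is torsion-free and $\bar B$ is projective in $\cM_\F$, then $B$ is projective. Indeed, $\Ext^1(B,B')$ vanishes when $\varpi B'=0$, hence when $B'$ is torsion. When $B'$ is torsion-free, $\Ext^1(B,B')/\varpi$ embeds in $\Ext^1(B,\bar B')=0$.

There are finitely many orbits in $\cN$, and the component groups of the stabilizers are 2-groups. We assume that $\K$ splits these groups, also for all Levi subgroups. Let $\mathfrak A$ be the set of pairs $(\rc,\cE)$, where $\rc$ is an orbit and $\cE$ is an irreducible equivariant $\K$-local system on $\rc$. Each $\cE$ has a unique $\Z$-form $\cE_\Z$ up to isomorphism, and its reduction is irreducible. The resulting objects $\IC_\F(\rc,\cE)$ are the simple objects of $\cM_\Z$. The object $\IC_\Z(\rc,\cE)$ is torsion-free. Its reduction contains $\IC_\F(\rc,\cE)$ once, and the other composition factors are supported on $\bar\rc\setminus\rc$.

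\subsection{}\label{springer}
The results in this subsection and the next are in \cite[\S\S3--10, 14]{Lu} and \cite{LS} for case (a), and in \cite{X1,X2} and \cite[\S3]{X3} for cases (b) and (c). We take $\K$ large enough for them to hold over $\K$.

A pair is cuspidal if all proper restrictions of its $\IC_\K$ vanish. Distinct cuspidal pairs of $G$ have distinct central characters. A \emph{cuspidal datum} $\bd$ is a standard Levi subgroup $L$ with a cuspidal pair $(\rc_L,\cE_L)$ for $L$. The group $\cW=\cW_\bd=N_G(L)/L$ preserves this pair. In cases (b) and (c) the only cuspidal datum has $L=T$. Put
\[C=\IC_\Z(\rc_L,\cE_L),\qquad \cI=\Ind_LC,\]
and let $\cW^\wedge$ be the set of irreducible representations of $\cW$. There is a bijection
\[\gamma:\mathfrak A\xrightarrow{\sim}\{(\bd,\rho)\mid\rho\in\cW_\bd^\wedge\}\]
and, for each $\bd$, an action of $\cW$ on $\K\otimes\cI$ such that
\begin{equation}\label{dec}
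\K\otimes\cI=\bigoplus_{\rho\in\cW^\wedge}\rho\otimes\IC_\K(\gamma^{-1}(\bd,\rho)).
\end{equation}
The unit representation corresponds to the summand with the same support as $\cI$. The standard Levi subgroups $M\supset L$ correspond to the standard parabolic subgroups $\cW_M$ of $\cW$. The same results hold for $M$, and $\Ind_M$ carries the action of $\cW_M$ to the restriction of the action of $\cW$.

Up to central isogeny $L$ is $GL_d^m\times G_0$. Here $d=1$ or $2$, and $G_0$ is trivial or is a group as in \ref{cases}(a). The group $\cW$ is $W_m=\{\pm1\}^m\rtimes\fS_m$, except when $G$ has type $D$ and $L=T$; it is then the subgroup $W'_m$ of type $D_m$. By a \emph{Young subgroup} of type $\lambda$ we mean $\fS_\lambda\subset\fS_m$ for a composition $\lambda$ of $m$, or, in $W_m'$, its conjugate by the last sign change. The corresponding $M$ is $\prod GL_{d\lambda_i}\times G_0$ up to central isogeny, and $M\neq G$ if $L\neq G$.

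Representations of $W_m$ are labelled by pairs of partitions $(\mu,\nu)$, the unit one by $((m),\emptyset)$. Those of $W'_m$ are labelled by unordered pairs, with a sign if $\mu=\nu$. Closed formulas for $\gamma$ in terms of symbols are in \cite{Lu,LS} and \cite[\S\S8--10]{X3}.

\subsection{}\label{action}
We recall how $\cW$ acts. Let $Z$ be $Z(L)^0$, $\mathfrak t$ or $\mathfrak t^*$ in the three cases. Let $\Sigma\subset\fX_L$ be the image of $Z\times\rc_L$, and let $\Sigma_{\rm reg}$ be the set of its points whose semisimple part has connected stabilizer $L$. Put
\[\tilde C=\Z_Z[\dim Z]\boxtimes C,\qquad\tilde\cI=\Ind_L\tilde C,\qquad Y=G\cdot\Sigma_{\rm reg}.\]
Then $q^{-1}(\Sigma_{\rm reg})\subset Y$, and $\pi:G\times^L\Sigma_{\rm reg}\to Y$ is a Galois covering with group $\cW$. Up to shifts, $\tilde\cI|_\cN=\cI$ and $\tilde\cI|_Y=\pi_*\tilde\cE$, where $\tilde\cE$ is the $\Z$-local system defined by $\cE_L$. After tensoring with $\K$, the restriction maps
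\begin{equation}\label{two}
\End(\cI)\longleftarrow\End(\tilde\cI)\longrightarrow\End(\pi_*\tilde\cE)=\bigoplus_{w\in\cW}\Hom(w^*\tilde\cE,\tilde\cE)
\end{equation}
are isomorphisms. The element $w$ acts by a basis vector $\theta_w$ of one of the lines $\K\otimes\Hom(w'^*\tilde\cE,\tilde\cE)$, and each line occurs once.

\subsection{}\label{schur}
Let $V=\Z^m$ and $E=(V\oplus V)^{\otimes m}$. Let $\fS_m$ permute the tensor factors, and let the $i$-th sign change act by $(1,-1)$ on the $i$-th factor. The vectors $(v_j,\pm v_j)$ give a basis of $E$ permuted by $W_m$. Hence $E$ is a direct sum of modules $\Z[\cW/\cW_M]$ with $\cW_M$ a Young subgroup. Define
\[\bS(\cW)=\End_{\Z\cW}(E).\]
Let $S(m,a)=\End_{\fS_a}(V^{\otimes a})$ be the classical Schur algebra. Since $2$ is invertible,
\[\bS(W_m)=\bigoplus_{a+b=m}S(m,a)\otimes S(m,b),\qquad \bS(W'_m)=\bS(W_m)\rtimes\langle\sigma\rangle,\]
where $\sigma$ exchanges the two copies of $V$ in every factor. For the second formula, note that a sign change acts on $\bS(W'_m)$ by conjugation, with fixed subalgebra $\bS(W_m)$, and anticommutes with $\sigma$. The first algebra is a hyperoctahedral Schur algebra \cite{RG}. For $m=0$ it is $\Z$.

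Let $\Delta(\mu)$ be the Weyl module of $GL_m$ over $\Z$ of highest weight $\mu$. Let $D(\mu)$ be its simple quotient and $d_{\mu\mu'}=[\bar\Delta(\mu):D(\mu')]$. For $\rho=(\mu,\nu)\in W_m^\wedge$ put
\[\Delta(\rho)=\Delta(\mu)\boxtimes\Delta(\nu),\qquad D(\rho)=D(\mu)\boxtimes D(\nu).\]
For $W'_m$ we induce these modules to $\bS(W_m')$ if $\mu\neq\nu$. If $\mu=\nu$ we let $\sigma$ act by plus or minus the flip, and we name the two representations $(\mu,\pm)$ so that (S2) holds. Put $d_{\rho\rho'}=[\bar\Delta(\rho):D(\rho')]$. We have the following properties.
\begin{enumerate}
\item[(S1)] The $D(\rho)$, $\rho\in\cW^\wedge$, are the distinct simple $\bS(\cW)$-modules, and $\bS(\cW)/\varpi$ has finite global dimension.
\item[(S2)] $\Delta(\rho)$ is a lattice in $\Hom_\cW(\rho,\K\otimes E)$ with head $D(\rho)$. The matrix $(d_{\rho\rho'})$ is unitriangular for some total order.
\item[(S3)] If $\Ext^1_{\bS(\cW)/\varpi}(\bar\Delta(\rho),D(\rho'))\neq0$, then $\rho'\neq\rho$ and $d_{\rho'\rho}\neq0$.
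\end{enumerate}
For $W_m$ these follow from the theory of classical Schur algebras \cite{G1,Do}. For (S3), embed $D(\rho')$ in the contravariant dual of $\bar\Delta(\rho')$, on which $\Ext^1(\bar\Delta(\rho),-)$ vanishes. They pass to $W'_m$ by Clifford theory, since $\Ext$ groups over the crossed product are the $\sigma$-invariants in those over $\bS(W_m)/\varpi$.

\subsection{}\label{main}
We can now state the main result.

\begin{thm}
There is an $\Z$-linear equivalence of abelian categories
\[\Phi:\cM_\Z\xrightarrow{\sim}\bigoplus_{\bd}\bS(\cW_\bd)\text{\rm -mod},\]
with values in finitely generated modules, which has the following property. If $\gamma(\rc,\cE)=(\bd,\rho)$ and $j:\rc\to\cN$ is the inclusion, then
\[\Phi(\IC_\F(\rc,\cE))\cong D(\rho),\qquad \Phi({}^pj_!\cE_\Z[\dim\rc])\cong\Delta(\rho),\]
and $\Phi(\IC_\Z(\rc,\cE))$ is a lattice in $\K\otimes\Delta(\rho)$.
\end{thm}

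In cases (b) and (c) there is a single summand. For instance, for $\mathfrak{sp}(2n)$, $\mathfrak o(2n+1)$ and their duals in characteristic 2, the category $\cM_\F$ is that of polynomial representations of $GL_n\times GL_n$ over $\F$ of total degree $n$.

\begin{coro}
Let $\gamma(\rc,\cE)=(\bd,\rho)$ and $\gamma(\rc',\cE')=(\bd',\rho')$. The multiplicity of $\IC_\F(\rc',\cE')$ in the reduction of $\IC_\Z(\rc,\cE)$ is $0$ if $\bd\neq\bd'$, and is $d_{\rho\rho'}$ if $\bd=\bd'$.
\end{coro}

For $W_m$ we have $d_{\rho\rho'}=d_{\mu\mu'}d_{\nu\nu'}$, where $\rho=(\mu,\nu)$ and $\rho'=(\mu',\nu')$. For $W'_m$ the number $d_{\rho\rho'}$ is
\begin{itemize}
\item $d_{\mu\mu'}d_{\nu\nu'}+d_{\mu\nu'}d_{\nu\mu'}$ if $\mu\neq\nu$ and $\mu'\neq\nu'$;
\item $d_{\mu\mu'}d_{\nu\nu'}$ if exactly one of the two labels has equal parts;
\item $d_{\mu\mu'}(d_{\mu\mu'}+\epsilon\epsilon')/2$ if $\rho=(\mu,\epsilon)$ and $\rho'=(\mu',\epsilon')$.
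\end{itemize}

\subsection{}
In section \ref{sec-ind} we show that $\End(\cI)=\Z\cW$. In section \ref{sec-A} we study an analogue in type $A$ of the Gelfand--Graev representation. In section \ref{sec-proof} we use it to show, by induction on the rank, that $\Hom_\cW(E,\cI)$ is projective with endomorphism algebra opposite to $\bS(\cW)$. The main step is then to separate the cuspidal sheaves of $G$ from all others. For this we use the finite global dimension in (S1), and no stalk has to be computed.

\section{Induction and restriction}\label{sec-ind}

\subsection{}\label{exact}
The following is known over $\mathbb C$ (see \cite{AM}), and the usual argument applies here.

\begin{lem}
On sheaves supported on $\cN$ or $\cN_M$, the functors $\Res_P$, $\Res'_P$ and $\Ind_P$ are $t$-exact. They preserve torsion-free objects and commute with $B\mapsto\bar B$.
\end{lem}
\begin{proof}
Let $\rc\subset\cN$ and $\rc'\subset\cN_M$ be orbits and $x\in\rc'$. Then
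\[\dim(\rc\cap q^{-1}(x))\leq\tfrac12(\dim\rc-\dim\rc').\]
This is \cite[1.2]{Lu} in case (a) and \cite[Proposition 3.1(i)]{X3} in case (b); the latter proof also applies in case (c) (see \cite[2.6]{X3}). So over $\F$ the functor $\Res_P$ is right $t$-exact, and by duality $\Res'_P$ is left $t$-exact. Braden's theorem \cite{Br,Ri} gives $\Res_P\cong\Res'_{P^-}$, where $P^-$ is the opposite parabolic subgroup. Hence both functors are $t$-exact, and by adjunction so is $\Ind_P$. The functors commute with $\F\otimes^L-$. By \ref{coef} they preserve torsion-free perverse sheaves as well as torsion ones, and the lemma follows.
\end{proof}

Call a perverse sheaf $B$ \emph{cuspidal} if $\Res_PB=0$ for all $P\neq G$. Cuspidal objects form a Serre subcategory. If $(\rc,\cE)$ is a cuspidal pair, then $\IC_\Z(\rc,\cE)$ is cuspidal, since its proper restrictions are torsion-free and vanish over $\K$. Hence $\IC_\F(\rc,\cE)$ is cuspidal too. For cuspidal $B$, any $B'$ and $P\neq G$, adjunction gives
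\begin{equation}\label{orth}
\Hom(B,\Ind_PB'[k])=\Hom(\Ind_PB',B[k])=0\quad\text{for all }k.
\end{equation}

\subsection{}\label{mackey}
We need a case of the Mackey formula (compare \cite[Theorem 2.2]{AHJR3}).

\begin{lem}
Let $P=LU$ and $P'=L'U'$ be parabolic subgroups. Let $B$ be an equivariant complex on $\fX_L$ all of whose proper restrictions vanish. Then $\Res_{P'}\Ind_PB=0$ unless $L'$ contains a conjugate of $L$. The complex $\Res_P\Ind_PB$ is an iterated extension of the $w^*B$, $w\in N_G(L)/L$.
\end{lem}
\begin{proof}
We may assume $T\subset L\cap L'$. By base change, $\Res_{P'}\Ind_PB$ is an iterated extension of terms indexed by the double cosets $P'gP$, $g\in N_G(T)$. Write $P_1=L_1U_1$ and $B_1$ for the conjugates of $P$ and $B$ by $g$. The term for $g$ is obtained from $B_1$ by pull-back and $!$-direct image through the stack $[(\fX_{P_1}\cap\fX_{P'})/(P_1\cap P')]$. This stack maps to the fibre product of
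\[[\fX_{L_1\cap P'}/(L_1\cap P')]\quad\text{and}\quad[\fX_{P_1\cap L'}/(P_1\cap L')]\quad\text{over}\quad[\fX_{L_1\cap L'}/(L_1\cap L')].\]
The decomposition into root subgroups or root spaces shows that the map is smooth, and that its fibres are quotients of an affine space of dimension $\dim(U_1\cap U')$ by $U_1\cap U'$. They have the compactly supported cohomology of a point. So the term is a shift of $\Ind_{P_1\cap L'}\Res_{L_1\cap P'}B_1$, and it vanishes unless $L_1\subset L'$. If $P'=P$, this forces $L_1=L$, and the term is then $B_1$ with no shift.
\end{proof}

\subsection{}\label{end}
Let $\bd$ be a cuspidal datum. For $L=T$ over $\mathbb C$ the next result is in \cite{AHJR1}. Our proof does not use the Fourier transform, which is not available in case (a) for $p=2$.

\begin{prop}
Assume that $\bar C$ is simple. Then $\End(\cI)$ is the subring $\Z\cW$ of $\End(\K\otimes\cI)=\K\cW$.
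\end{prop}
\begin{proof}
The perverse sheaf $\tilde C_\F=\F\otimes^L\tilde C$ is simple, and it is a shifted local system on $\Sigma$. By Lemma \ref{mackey}, $N=\Res_L\Ind_L\tilde C_\F$ is perverse and all its composition factors are $\tilde C_\F$.

Let $f$ be a nonzero endomorphism of $\Ind_L\tilde C_\F$. The adjoint morphism $f^\flat:N\to\tilde C_\F$ is nonzero, hence surjective, and its kernel again has all composition factors $\tilde C_\F$. At a point $y\in\Sigma$ the stalks of these three sheaves lie in one and the same degree. So $f^\flat$ is surjective on the stalk at $y$. Now $f^\flat$ factors through $\Res_Lf$, whose stalk at $y$ depends only on $f|_{q^{-1}(y)}$. Thus $f|_{q^{-1}(y)}\neq0$. Taking $y\in\rc_L$ and $y\in\Sigma_{\rm reg}$, we get $f|_\cN\neq0$ and $f|_Y\neq0$.

Since $\End(\tilde\cI)/\varpi$ embeds in $\End(\Ind_L\tilde C_\F)$, both maps in \eqref{two} are injective modulo $\varpi$. Their targets are free of rank $|\cW|$, and their source is finitely generated of the same rank. So both are isomorphisms over $\Z$. The monodromy of $\tilde\cE$ has order prime to $\ell$, so each $\Hom(w^*\tilde\cE,\tilde\cE)$ is generated by an isomorphism. Thus $\theta_w$ is a scalar multiple of such a generator. The scalar is a unit because $\theta_w$ has finite order. Hence the $\theta_w$ form an $\Z$-basis.
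\end{proof}

\section{Groups of type $A$}\label{sec-A}

In this section $H$ is a connected reductive group whose simple factors have type $A$, and $\ell\nmid|Z(H)/Z(H)^0|$. In cases (b) and (c) it is a Levi subgroup of $G$. The variety $\cN_H$ is equivariantly homeomorphic to a product of nilpotent varieties of general linear groups, compatibly with parabolic subgroups. We use the following consequences of the Jordan normal form. Every non-regular orbit meets a proper Levi subgroup or subalgebra. A regular element lies in $\fX_P$ for exactly one $P$ in each conjugacy class, and its image under $q$ is regular. The component group of a stabilizer is a quotient of $Z(H)/Z(H)^0$, and equals it for a regular element.

\subsection{}\label{dist}
The next lemma is a version of \cite[Proposition 2.6]{AHJR2}.

\begin{lem}
A cuspidal object $B\in\cM_\F(H)$ which vanishes on the regular orbit is zero.
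\end{lem}
\begin{proof}
Otherwise let $\rc$ be an orbit which is open in the support of $B$. Choose $x\in\rc\cap\cN_M$, with $P=MU$ proper. A cocharacter contracts $q^{-1}(x)$ to $x$, so $q^{-1}(x)$ meets the support of $B$ only in $\rc$. The intersection is the attracting cell of $x$ in the smooth variety $\rc$, hence an affine space \cite{BB}. On it $B$ is a nonzero shifted local system, which is constant because it is equivariant for the contracting action. So $(\Res_PB)_x\neq0$, a contradiction.
\end{proof}

\subsection{}\label{gg}
Fix a character $\chi:Z(H)/Z(H)^0\to\Z^\times$. There is a standard Levi subgroup $L$ of $H$ such that, for standard $M$, the character $\chi$ factors through $Z(M)/Z(M)^0$ if and only if $M\supset L$. For $H=SL_r$ its blocks have size equal to the order of $\chi$. For $M\supset L$, let $\cL_M$ be the local system defined by $\chi$ on the regular orbit of $\cN_M$, let $j$ be the inclusion of that orbit, and put
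\[\Gamma_M={}^pj_!\cL_M[\dim\cN_M].\]
For the other $M$ put $\Gamma_M=0$. Let $C_H=j_{!*}\cL_L[\dim\cN_L]$. All cuspidal data of $H$ arise in this way \cite[10.3]{Lu}.

\begin{prop}
The object $\bar C_H$ is simple. The object $\Gamma_H$ is projective. It is isomorphic to the saturated subobject of $\Ind_LC_H$ which spans, over $\K$, the simple summand with support $\cN_H$.
\end{prop}
\begin{proof}
For each $M$, the module $\Hom(\Gamma_M,B)$ is the $\chi$-eigenspace of $Z(H)$ in the stalk of $B$ at a regular element, in degree $-\dim\cN_M$. This is an exact functor of $B$, so $\Gamma_M$ is projective. The stalk of $\Ind_MB$ at a regular element of $\cN_H$ is, up to shift, the stalk of $B$ at a regular element of $\cN_M$. Hence $\Hom(\Gamma_H,\Ind_MB)=\Hom(\Gamma_M,B)$ functorially in $B$, that is,
\[\Res_M\Gamma_H=\Gamma_M.\]
In particular $\Gamma_L$ and its quotient $\bar C_H$ are cuspidal for $L$. By Lemma \ref{dist}, $\bar C_H$ is simple.

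For $M\supset L$ let $\phi_M:\Gamma_M\to\Ind_L^MC_H$ be adjoint to the natural map $\Gamma_L\to C_H$. It is an isomorphism on the regular orbit. We show by induction on $\dim H$ that $\bar\phi_H$ is injective. If $L\subset M\neq H$, then $\bar\phi_M$ is adjoint to $\bar\phi_H$, so it is the composite of $\Res_M\bar\phi_H$ with another map. Hence $\Res_M\bar\phi_H$ is injective. If $M\not\supset L$, then $\Res_M\bar\Gamma_H=0$. So $\ker\bar\phi_H$ is cuspidal, and it is zero by Lemma \ref{dist}.

The image of $\phi_H$ is torsion-free, so the reduction of $\ker\phi_H$ embeds in $\ker\bar\phi_H=0$. Thus $\phi_H$ is injective. Its cokernel is torsion-free because $\bar\phi_H$ is injective. Finally, $\K\otimes\Gamma_H$ is a subobject of a semisimple sheaf and has no quotient supported outside the regular orbit. So it is the stated summand.
\end{proof}

\section{Proof of the theorem}\label{sec-proof}

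We prove the following statement along with the theorem, by induction on the rank of $G$:
\begin{itemize}
\item[$(*)$] for each cuspidal pair $(\rc,\cE)$ of $G$, the reduction of $\IC_\Z(\rc,\cE)$ is simple, and it is projective in $\cM_\F$.
\end{itemize}

\subsection{}\label{young}
Let $\bd$ be a cuspidal datum with $L\neq G$, and let $\cW_M$ be a Young subgroup.

\begin{lem}
The object $\bar C$ is simple, so that $\cW$ acts on $\cI$. The object of invariants $\cI^{\cW_M}$ is of the form $\Ind_M\Gamma$, and it is projective.
\end{lem}
\begin{proof}
There is a central isogeny $H\times G_0\to M$, where $H$ is generated by $Z(M)^0$ and the linear factors of $M$. In cases (b) and (c) we have $H=M$. The group $Z(H)/Z(H)^0$ is a 2-group, since it embeds in $Z(M)/Z(M)^0$, a quotient of $Z(G)$. As the groups are connected, $\cM_\Z(M)$ is a full subcategory of $\cM_\Z(H\times G_0)$ closed under subquotients.

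The cuspidal pair of $L$ is the product of a pair for $L\cap H$ as in \ref{gg} and a cuspidal pair for $G_0$. Let $C_0$ be the $\IC_\Z$ sheaf of the latter. By $(*)$ for $G_0$, the object $\bar C_0$ is simple and projective. So $C_H\boxtimes C_0$ is torsion-free with simple reduction. It therefore has no subobject or quotient of smaller support, and equals $C$. Proposition \ref{end} now applies.

Put $\Gamma=\Gamma_H\boxtimes C_0$. By Proposition \ref{gg} it is a saturated subobject of $\Ind_L^MC$, and over $\K$ it spans the summand corresponding to the unit representation of $\cW_M$. By Lemma \ref{exact} and \ref{springer}, $\Ind_M\Gamma$ and $\cI^{\cW_M}$ are saturated subobjects of $\cI$ with the same span. So they are equal.

Every simple object of $\cM_\F(H\times G_0)$ is an external product of simple objects. Since $\bar\Gamma_H$ and $\bar C_0$ are projective, the K\"unneth formula shows that $\Ext^1(\bar\Gamma,-)$ vanishes on it. So $\bar\Gamma$ is projective, and so is $\Gamma$ by \ref{coef}. The functor $\Ind_M$ has an exact right adjoint and therefore preserves projective objects.
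\end{proof}

\subsection{}\label{proj}
For $L\neq G$ define
\[\bP_\bd=\Hom_\cW(E,\cI)=(E^*\otimes\cI)^\cW.\]
By \ref{schur} and Lemma \ref{young}, this is a torsion-free projective object, and a direct sum of objects induced from proper Levi subgroups. For $L=G$ put $\bP_\bd=C$.

\begin{lem}
We have $\End(\bP_\bd)=\bS(\cW_\bd)^{\rm op}$, and $\Hom(\bP_\bd,\bP_{\bd'})=0$ for $\bd\neq\bd'$.
\end{lem}
\begin{proof}
All these modules are $\Z$-free. By \eqref{dec},
\begin{equation}\label{PK}
\K\otimes\bP_\bd=\bigoplus_\rho\Hom_\cW(\K\otimes E,\rho)\otimes\IC_\K(\gamma^{-1}(\bd,\rho)).
\end{equation}
This proves the second assertion. It also shows that $\End(\bP_\bd)$ and $\bS(\cW)$ have the same rank, which settles the case $L=G$. Let $L\neq G$. The action of $\bS(\cW)$ on $E$ gives a map $\bS(\cW)^{\rm op}\to\End(\bP_\bd)$. By Proposition \ref{end},
\[\Hom(\cI,\bP_\bd)=\Hom_\cW(E,\Z\cW)=E^*.\]
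So $\Hom(\cI,-)$ gives a map $\End(\bP_\bd)\to\End_\cW(E^*)=\bS(\cW)^{\rm op}$, which is left inverse to the first. A split injection between free modules of equal finite rank is bijective.
\end{proof}

\subsection{}\label{split}
Let $\bP'$ be the sum of the $\bP_\bd$ with $L\neq G$, and let $\bS'=\End(\bP')^{\rm op}$. As $\bP'$ is projective, its simple quotients correspond to the simple $\bS'$-modules. By (S1) and the bijectivity of $\gamma$, their number is the number of non-cuspidal pairs. By \eqref{orth}, no $\IC_\F$ of a cuspidal pair is among them. So
\begin{equation}\label{dich}
\text{every simple object is a quotient of $\bP'$, or is $\IC_\F$ of a cuspidal pair.}
\end{equation}
In particular, an object $B\in\cM_\F$ with $\Hom(\bP',B)=0$ is cuspidal.

\begin{prop}
Let $(\rc,\cE)$ be a cuspidal pair and $C_\F=\IC_\F(\rc,\cE)$. For every simple object $D\not\cong C_\F$ and all $k$, we have
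\[\Hom(C_\F,D[k])=\Hom(D,C_\F[k])=0\]
in the equivariant derived category over $\F$. Moreover, $(*)$ holds.
\end{prop}
\begin{proof}
If $D$ is cuspidal, then by \eqref{dich} it comes from another cuspidal pair. Its central character then differs from that of $C_\F$, and the vanishing follows.

Suppose that $D$ is a quotient of $\bP'$. By (S1), the module $\Hom(\bP',D)$ has a finite projective resolution over $\bS'/\varpi=\End(\bar\bP')^{\rm op}$. This resolution is obtained by applying $\Hom(\bP',-)$ to a complex
\[0\to Q_r\to\dots\to Q_0\to Q_{-1}=D\to0,\]
where $Q_0,\dots,Q_r$ are direct summands of sums of copies of $\bar\bP'$. The homology objects of the complex are killed by $\Hom(\bP',-)$, so they are cuspidal.

Say that an object of $\cM_\F$ is \emph{orthogonal} if it has no nonzero morphism to or from any shift of a cuspidal object. By \eqref{orth}, $Q_0,\dots,Q_r$ are orthogonal. Let $B_s$ be the cokernel of $Q_{s+1}\to Q_s$, so that $B_r=Q_r$. Suppose that $B_s$ is orthogonal, with $s\geq0$. The kernel of $B_s\to Q_{s-1}$ is a homology object, hence a cuspidal subobject of $B_s$, hence zero. If $s\geq1$, the exact sequence
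\[0\to B_s\to Q_{s-1}\to B_{s-1}\to0\]
shows that $B_{s-1}$ is orthogonal. By descending induction, $B_0$ is orthogonal and the nonzero map $B_0\to D$ is injective. So $D\cong B_0$ is orthogonal, which proves the first assertion.

An extension of $C_\F$ by itself has no subobject or quotient supported outside $\rc$. It is therefore the intermediate extension of its restriction to $\rc$. That restriction is split, because the component group has order prime to $\ell$. So $\Ext^1(C_\F,-)$ vanishes on all simple objects, and $C_\F$ is projective. The composition factors of the reduction of $\IC_\Z(\rc,\cE)$ are cuspidal and have the central character of $\cE$. By \eqref{dich} they all equal $C_\F$, which occurs once. This proves $(*)$.
\end{proof}

\subsection{}
We now finish the proof of Theorem \ref{main}. Let $\bP=\bigoplus_\bd\bP_\bd$ and $\Phi=\Hom(\bP,-)$. By $(*)$, \ref{coef} and \eqref{dich}, the object $\bP$ is projective and maps onto every simple object. If $\Phi(B)=0$, then $\bar B=0$ and so $B=0$. Hence $\bP$ is a projective generator, and by Lemma \ref{proj} the functor $\Phi$ is an equivalence with the stated target.

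We identify $\mathfrak A$ with the set of labels $(\bd,\rho)$ by $\gamma$. For $a,b\in\mathfrak A$ we put $d_{ab}=0$ if their cuspidal data differ. By \eqref{PK}, $\Phi(\IC_\Z(a))$ is a lattice in $\K\otimes\Delta(a)$. There is a permutation $\tau$ of $\mathfrak A$ with $\Phi(\IC_\F(b))=D(\tau b)$. Since the composition factors of the reduction do not depend on the lattice,
\[[\,\overline{\IC_\Z(a)}:\IC_\F(b)\,]=d_{a,\tau b}.\]
For $a=b$ the left side is $1$. By (S2), $\tau a\leq a$ for all $a$, for a suitable total order. Hence $\tau$ is the identity. (Unitriangularity is used in a similar way in \cite{JLS}.) This also proves Corollary \ref{main}.

Finally let $a=(\rc,\cE)$ and let $B$ be the object with $\Phi(B)=\Delta(a)$. It is torsion-free, is supported on $\bar\rc$, and has head $\IC_\F(a)$. Suppose that $\Ext^1(\bar B,\IC_\F(b))\neq0$ for $b=(\rc',\cE')$. By (S3), $b\neq a$ and $d_{ba}\neq0$. By Corollary \ref{main} and \ref{coef}, this forces $\rc\subset\bar\rc'\setminus\rc'$. So $\bar B$ is projective among $\F$-sheaves supported on $\bar\rc$. By the argument of \ref{coef}, $B$ is a projective cover of $\IC_\F(a)$ among $\Z$-sheaves supported on $\bar\rc$. By adjunction, so is ${}^pj_!\cE_\Z[\dim\rc]$. The two objects are therefore isomorphic. \qed

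\section{Complement}

\subsection{}\label{clean}
Mautner's conjecture \cite[Conjecture 5.1]{AHJR4} concerns a complex connected reductive group and a prime $\ell$ which is rather good, that is, good and prime to the order of the component group of the centre. It states that $\IC_\F(\rc,\cE)$ has zero stalks outside $\rc$ whenever $(\rc,\cE)$ is cuspidal over $\K$.

\begin{thm}
In the setting of \ref{cases}, let $(\rc,\cE)$ be a cuspidal pair. Then $\IC_\F(\rc,\cE)$ and $\IC_\Z(\rc,\cE)$ have zero stalks and costalks outside $\rc$. Consequently Mautner's cleanness conjecture holds for every complex connected reductive group.
\end{thm}
\begin{proof}
We use the standard passage from orthogonality to cleanness (see \cite{RR}). Let $\iota$ be the inclusion of $\bar\rc\setminus\rc$. No perverse cohomology sheaf of $\iota_*\iota^*C_\F$ has $C_\F$ as a composition factor. By Proposition \ref{split},
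\[\End(\iota^*C_\F)=\Hom(C_\F,\iota_*\iota^*C_\F)=0,\]
so $\iota^*C_\F=0$. In the same way $\iota^!C_\F=0$. The statement over $\Z$ follows from $(*)$ and Nakayama's lemma. By \cite[Theorem 5.2 and Lemma 2.5]{AHJR4}, the conjecture reduces to simply connected groups of type $B$, $C$ or $D$ with $\ell$ odd.
\end{proof}

In particular, the orthogonal decomposition of the equivariant derived category and the classification of supercuspidal pairs in \cite[Theorem 1.6]{AHJR4} hold unconditionally.

\subsection{}
We next determine the modular induction series in the setting of \ref{cases}. Let $\gamma(\rc,\cE)=(\bd,\rho)$, where $\rho$ has label $(\mu,\nu)$. Write $\mu=\sum_i\ell^i\mu^{(i)}$ and $\nu=\sum_i\ell^i\nu^{(i)}$ with $\ell$-restricted partitions $\mu^{(i)},\nu^{(i)}$. Let $\lambda$ have $|\mu^{(i)}|+|\nu^{(i)}|$ parts equal to $\ell^i$ for each $i$.

\begin{prop}
Suppose $L\ne G$, and that $B=\IC_\F(\rc,\cE)$ is a quotient of $\Ind_MD$, with $M$ standard and $D$ simple and cuspidal. Then $M\supset L$, the group $\cW_M$ is a Young subgroup whose type is a rearrangement of $\lambda$, and $D$ is the head of the object $\Gamma$ of \ref{young}. In particular $B$ is a quotient of $\cI$ if and only if $\mu$ and $\nu$ are $\ell$-restricted.
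\end{prop}
\begin{proof}
Write $M$, up to isogeny, as the product of its linear part $H$ and its classical factor, and write $D=D_H\boxtimes D_0$ accordingly. By Lemma \ref{dist}, $D_H$ is the head of some $\Gamma_H$. By \eqref{dich}, $D_0$ comes from a cuspidal pair. So $D$ is the head of $\Gamma$ for some cuspidal datum, for which $\cW_M$ is a Young subgroup, of type $\lambda'$ say. As $B$ is a quotient of $\Ind_M\Gamma$, the theorem shows that this datum is $\bd$.

The part of $E$ of weight $\kappa$ for the diagonal $GL_m$ is $\Z[W_m/\fS_\kappa]$. So $\kappa$ is a weight of $D(\mu)\otimes D(\nu)$ if and only if $B$ is a quotient of the invariants in $\cI$ of a Young subgroup of type $\kappa$. For $\ell$-restricted $\eta$, the module $D(\eta)$ has the weight $(1^{|\eta|})$ \cite[6.4]{G1}. By Steinberg's tensor product theorem, $\lambda$ is a weight of $D(\mu)\otimes D(\nu)$, and every weight is obtained by merging parts of $\lambda$. In particular $\lambda'$ is obtained in this way. Also, $B$ has a nonzero restriction to a Levi subgroup $M_1$ of type $\lambda$. By Lemma \ref{mackey}, $M_1$ contains a conjugate of $M$, so $\lambda'$ has at least as many parts as $\lambda$. Hence $\lambda'$ is a rearrangement of $\lambda$. Finally, a pair $(M,D)$ as in the statement always exists by adjunction, and $M=L$ exactly when $\lambda=(1^m)$.
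\end{proof}

Within a series, we have not compared our labels with those defined in \cite{AHJR2} by the Fourier transform.

\subsection{}
The method also applies to the other simple groups. Let $G$ be simply connected and $\fX=G$, with $\ell\neq p$. Assume either that $G=SL_n$ and $\ell\nmid n$, or that $G$ is exceptional, $\ell$ is good, and $p$ is zero or good. All component groups then have order prime to $\ell$, and the results on $\gamma$ and on central characters in \ref{springer} and \ref{action} remain valid \cite{Lu}.

For $SL_n$ we have $\cW=\fS_m$, and we take $E=V^{\otimes m}$. For exceptional $G$, every $L\neq G$ has type $A$. We take $E=\Z\cW$ if $\ell\nmid|\cW|$. In the remaining cases $L=T$ and $(G,\ell)$ is $(E_6,5)$, $(E_7,5)$, $(E_7,7)$ or $(E_8,7)$. We then take $E=\Z\cW\oplus\Z[\cW/\fS_\ell]$, where $\fS_\ell$ is a standard parabolic subgroup of type $A_{\ell-1}$.

\begin{thm}
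With these choices, $\bS(\cW)=\End_{\Z\cW}(E)$ has modules $\Delta(\rho)$ and $D(\rho)$ satisfying {\rm(S1)--(S3)}, and Theorem \ref{main} holds.
\end{thm}
\begin{proof}
Properties (S1)--(S3) are classical for $SL_n$ and clear if $\ell\nmid|\cW|$. In the four remaining cases a Sylow subgroup $Q$ of $\cW$ has order $\ell$, and we may take $Q\subset\fS_\ell$. Its normalizer preserves its parabolic closure $\fS_\ell$. This group has trivial centre and only inner automorphisms, so $N_\cW(Q)=N_{\fS_\ell}(Q)\times J$, with $|J|$ prime to $\ell$. The blocks of defect one correspond to the irreducible representations $\psi$ of $J$ and have inertial index $\ell-1$. As the characters of $\cW$ are real, the Brauer tree of each is a line with $\ell$ vertices, and the simple modules are self-dual.

The Brauer quotient of $\F[\cW/\fS_\ell]$ at $Q$ is $\F J$. So each of these blocks contains, up to isomorphism, exactly one non-projective indecomposable summand $X$ of $\F[\cW/\fS_\ell]$, namely the Green correspondent of $1\boxtimes\psi$. By uniqueness $X$ is self-dual. By \cite{G2} it is uniserial, and its composition factors are the edges at one vertex. These two facts force $X$ to be the simple module at an end of the line. Over $\Z$, a block without exceptional vertex is determined up to Morita equivalence by its tree \cite{Ro}. So our block is Morita equivalent to the principal block of $\Z\fS_\ell$, with $X$ going to the unit module. Hence each block of $\bS(\cW)$ is Morita equivalent to $\Z$ or to the principal block of $S(\ell,\ell)$. This defines $\Delta(\rho)$ and $D(\rho)$ and gives (S1)--(S3).

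In all cases $E$ is a sum of modules $\Z[\cW/\cW_M]$ with $M$ of type $A$, unless $L=G$. For exceptional $G$ these $M$ are proper, and section \ref{sec-proof} applies with $H=M$ and $G_0=1$. For $SL_n$ we may have $M=G$, which affects only \ref{split}. But there a cuspidal pair is the only pair with its central character. So \eqref{dich} follows from the same count, and $(*)$ follows from Proposition \ref{gg}.
\end{proof}

\subsection{}
The assumption that $\ell$ is odd cannot be removed from Theorem \ref{main} when $p\neq2$. For $G=SL_2$ and $\ell=2$, the category $\cM_\F$ has two simple objects, whereas $\mathfrak A$ has three elements.

\end{document}
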